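# Opetopic $n$-Categories and Iterated Enrichment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baez and Dolan defined $n$-coherent algebras of an operad $O$ as opetopic sets with enough universal cells. We prove, for every $O$ and every $n$, that inverting the equivalences between them yields the $\infty$-category of $O$-algebras in $(n,n)$-categories. One dimension bound in their definition must be raised by one, as in Cheng's formulation. Thus opetopic $n$-categories agree with the standard models and satisfy the homotopy hypothesis, and monoidal and stable $n$-categories are $E_1$- and $E_\infty$-algebras. We then remove the bound on dimension. Opetopic sets model all $(\infty,\infty)$-categories when universality is a structure, and the coinductively complete ones when it is a property. The latter include the $(\infty,r)$-categories for every $r$.

## 1 Introduction

A theorem proved with one definition of weak $n$-category is of limited use until that definition has been compared with the others. For a large family of definitions this has been done. Iterated complete Segal spaces, $\Theta_n$-spaces, $n$-complicial sets and iterated enriched $\infty$-categories all describe the same $(\infty,n)$-categories [BSP, Ha, Lo]. Among these are the $(n,n)$-categories, in which the $n$-morphisms with a given boundary form a set. We write $\mathcal C_n$ for the $\infty$-category of $(n,n)$-categories.

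The opetopic definition of Baez and Dolan [BD] has remained outside this family. It uses only sets of cells, has no degeneracies, and specifies composites by a universal property. It also gives, for each operad $O$, a notion of '$n$-coherent $O$-algebra', with $n$-categories as the case of the initial operad $I$. Baez and Dolan proposed to compare their definition with others by inverting the equivalences and examining the resulting homotopy category.

They described $n$-coherent algebras recursively, and worked them out for $n\le1$. Cheng related the different constructions of opetopes [C1] and proved that opetopic 2-categories are equivalent to bicategories [C2]. She also proposed a characterization of universal cells by composition spans, which she verified for $n\le2$ [C3]. Allioux, Finster and Sozeau [AFS] identified types with opetopic $\infty$-groupoids in an extension of homotopy type theory, where the cells already form homotopy types. We know of no earlier comparison for opetopic $n$-categories with $n\ge3$. Recent work of Peng [P] takes a comparison of this kind as a hypothesis.

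Let $\mathrm{Coh}_n(O)$ be the ordinary category of $n$-coherent $O$-algebras and maps preserving universal cells, and let $W$ be the class of equivalences. In Theorem 14 we prove
$$\mathrm{Coh}_n(O)[W^{-1}]\simeq \mathrm{Alg}_O(\mathcal C_n)$$
for all $O$ and $n$. This is an equivalence of $\infty$-categories, so it includes the comparison of homotopy categories. It needs one correction to the definition in [BD], which is already present in [C2]. Example 11 shows that without it the description of 1-coherent algebras in [BD] fails too.

The proof rests on one observation. Take an $O$-algebra $A$ in $\mathcal C_n$ and a set $X$ of objects meeting every equivalence class. The hom objects $A(f(a_1,\dots,a_k),b)$ form an algebra of the slice operad $(O_X)^+$ in $\mathcal C_{n-1}$, from which $A$ can be recovered. After $n$ such steps only sets remain, and they form an $n$-coherent $O$-algebra. Every $n$-coherent algebra arises in this way, and the category of choices at each step is weakly contractible. The first case of the recovery statement is Hermida's description of monoidal categories as representable multicategories [He]. The general case uses work of Gepner and Haugseng [GH] and of Chu and Haugseng [CH].

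In infinite dimensions the recursion defining universality has no starting point. One can mark the universal cells, following Street [S], or try to keep universality a property, as proposed by Makkai [M] and, coinductively, by Finster. We treat both options in Theorems 26 and 27. They give the $(\infty,\infty)$-categories and the coinductively complete $(\infty,\infty)$-categories studied in [ORW, GHe].

Section 2 contains the homotopy theory we need. Section 3 treats finite $n$, and Section 4 treats infinite dimensions. Section 5 transfers the results to the form of opetopes now most often used, in which infaces are not ordered.

By '$\infty$-category' we mean $(\infty,1)$-category, and $\mathcal S$ denotes spaces. A map of spaces is surjective if it is so on $\pi_0$. An 'operad' is a symmetric operad in sets with a set of types, regarded as an $\infty$-operad through its nerve. These form an ordinary category $\mathrm{Op}$, whose morphisms may change the types. We handle size with universes.

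## 2 Enrichment

In Section 2.1 we put enriched categories in a convenient form. In Section 2.2 we show that choosing a set of objects does not affect a homotopy theory. In Section 2.3 we trade one level of enrichment for one slice construction. Throughout, $V$ is an $\infty$-category with finite products, and a *point* of $v\in V$ is a map $1\to v$.

### 2.1 Enriched categories

We recall the following from [GH]. A *categorical algebra* in $V$ has a space $Y$ of objects, hom objects in $V$, and a coherently associative and unital composition. It is *complete* if the paths in $Y$ are exactly its equivalences. The complete ones form a reflective subcategory $\mathrm{Cat}(V)$, and the maps inverted by completion are the fully faithful, essentially surjective ones. A functor $\phi:V\to V'$ preserving finite products induces another, $\phi_*:\mathrm{Cat}(V)\to\mathrm{Cat}(V')$, which applies $\phi$ to hom objects and then completes. Finally, $\mathrm{Cat}(\mathcal S)$ is the $\infty$-category $\mathrm{Cat}_{(\infty,1)}$ of $\infty$-categories.

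**Proposition 1.** *$\mathrm{Cat}(V)$ is equivalent to the $\infty$-category of functors $V^{\rm op}\to\mathrm{Cat}_{(\infty,1)}$, $v\mapsto C^v$, such that each $C^1\to C^v$ is essentially surjective and, for $x,y\in C^1$, the presheaf $v\mapsto\mathrm{Map}_{C^v}(x,y)$ is represented by an object $C(x,y)$ of $V$. In these terms $\mathrm{Map}(\phi_*C,D)\simeq\mathrm{Map}(C,D\circ\phi)$.*

Proof - By the Yoneda lemma, a categorical algebra is a $V^{\rm op}$-diagram of Segal spaces, with constant space of objects $Y$, whose hom presheaves lie in $V$. A Segal space with objects $Y$ is an $\infty$-category with an essentially surjective functor from $Y$ [AF]. Since $1$ is initial in $V^{\rm op}$, a categorical algebra is thus a diagram $C$ as stated, with a surjection from $Y$ to the space of objects of $C^1$. Completeness says that this surjection is an equivalence.

By Yoneda again, maps $C\to D\circ\phi$ are maps to $D$ from the categorical algebra with hom objects $\phi C(x,y)$. These factor uniquely through its completion. ∎

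The points of $C$ form its space of objects $C^\simeq$.

**Definition 2.** Put $\mathcal C_0=\mathrm{Set}$ and $\mathcal C_{n+1}=\mathrm{Cat}(\mathcal C_n)$. Put $\mathrm{Cat}_{(\infty,0)}=\mathcal S$ and $\mathrm{Cat}_{(\infty,r+1)}=\mathrm{Cat}(\mathrm{Cat}_{(\infty,r)})$.

### 2.2 Flagged algebras

Let $\mathcal A(V)\to\mathrm{Op}$ be the cartesian fibration whose fiber over $O$ is the $\infty$-category $\mathrm{Alg}_O(V)$ of algebras for the cartesian product [Lu].

**Definition 3.** A *flag* on an $O$-algebra $A$ in $V$ is a set $X$ with a surjection $X\to\coprod_s\mathrm{Map}(1,A(s))$, where $s$ runs over the types of $O$. We write $\mathcal F(V)$ for the $\infty$-category of triples $(O,A,X)$.

Thus $X$ is a disjoint union of sets $X_s$. We use the same letter for an element of $X_s$ and its point of $A(s)$.

**Definition 4.** A functor $\mathcal E\to\mathcal B$ is a *cover* if, for every small ordinary category $K$:

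1. every functor $K\to\mathcal B$ lifts to $\mathcal E$;
2. for every cospan $b_0\to b_2\leftarrow b_1$ in $\mathrm{Fun}(K,\mathcal B)$, any lifts of $b_0$ and $b_1$ extend to a lift of the cospan.

Lifts are taken up to specified equivalence. These are right lifting properties, so covers are closed under pullback, composition, and limits of countable towers. The next argument, by contractible categories of lifts, is of a familiar kind; compare [Hi].

**Proposition 5.** *A cover $\mathcal E\to\mathcal B$ is a localization at the class $W$ of maps that it inverts.*

Proof - Let $\mathrm{Fun}([k],\mathcal E)^W$ consist of all functors and the natural transformations with components in $W$. By Mazel-Gee's theorem [MG], the simplicial space $k\mapsto|\mathrm{Fun}([k],\mathcal E)^W|$ presents $\mathcal E[W^{-1}]$. So it suffices to show that each fiber $L$ of $\mathrm{Fun}([k],\mathcal E)^W\to\mathrm{Map}([k],\mathcal B)$ is weakly contractible.

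By condition 1, $L$ is nonempty. Let $J$ be a finite poset. Condition 2, with $K=[k]\times J$, joins any functor $J\to L$ to a constant one by a cospan, so that functor is nullhomotopic. By subdivision, every map from a sphere to $|L|$ is represented by such a functor. ∎

**Proposition 6.** *The forgetful functor $\mathcal F(V)\to\mathcal A(V)$ is a cover.*

Proof - It is a pullback of the functor sending a surjection $X\to Y$, from a set to a space, to $Y$. Given $Y:K\to\mathcal S$, the diagram of sets
$$G(Y)=\coprod_{k\in K}\ \coprod_{\pi_0Y(k)}K(k,-)$$
admits an objectwise surjection to $Y$, by the Yoneda lemma. Given $Y_0\to Y_2\leftarrow Y_1$ and lifts $X_0,X_1$, take $X_2=X_0\amalg X_1\amalg G(Y_2)$. ∎

### 2.3 Representable algebras of slice operads

Let $X$ be a set over the set of types of $O$. The operad $O_X$ has $X$ as its set of types. Its operations are the *frames* $(f;a;b)$, where $f\in O(s_1,\dots,s_k;s)$, $a\in\prod_iX_{s_i}$ and $b\in X_s$.

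Let $T_X^+$ be the operad whose algebras in sets are the operads with types $X$. For such an operad $P$, the *slice* $P^+$ is the operad of elements of the $T_X^+$-algebra $P$ [BD, §3]. Its types are the operations of $P$. Its operations are the ways of composing these along a tree, possibly with no nodes, and permuting the arguments.

An $(O_X)^+$-algebra $H$ in $V$ therefore has an object $H_f(a;b)$ for each frame. When $f$ is an identity we write $H(a,b)$.

**Definition 7.** A point $u$ of $H_f(a;b)$ is *universal* if composition with $u$ gives an equivalence $H(b,b')\to H_f(a;b')$ for every $b'\in X_s$. A set of homotopy classes of universal points is *sufficient* if it contains one for each pair $(f,a)$ and is closed under the operations of $(O_X)^+$. We call $H$ *representable* if it has a sufficient set. We write $\mathcal R(V)$ for the $\infty$-category of triples $(O,X,H)$ with $H$ representable, and maps preserving universal points.

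**Proposition 8.** *Let $H$ be representable. Composition with universal points $u_i$ of $H_{g_i}(a^i;b_i)$ gives equivalences*
$$H_f(b_1,\dots,b_k;c)\to H_{f\cdot(g_1,\dots,g_k)}(a^1,\dots,a^k;c).\tag{1}$$
*The set of all universal points is sufficient. A map sending a sufficient set to universal points preserves all universal points.*

Proof - We may compute in the homotopy category of $V$. If $u$ is universal for $(f,a)$, the other universal points for $(f,a)$ are exactly its composites with invertible points of the objects $H(b,b')$. This proves the last claim. It also reduces (1) to the case where the $u_i$ lie in a sufficient set.

Choose a point $u$ of some $H_f(b_1,\dots,b_k;d)$ in that set. Both $u$ and $u\cdot(u_1,\dots,u_k)$ are universal, so they compatibly identify the two sides of (1) with $H(d,c)$. By (1), composites of universal points are universal. Identities and permutations of universal points are clearly universal. ∎

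In particular, a functor preserving finite products induces a functor $\mathcal R(V)\to\mathcal R(V')$.

**Theorem 9.** *There is an equivalence $\partial:\mathcal F(\mathrm{Cat}(V))\to\mathcal R(V)$, natural in $V$ and preserving $O$ and $X$. For $H=\partial A$ we have*
$$H_f(a;b)\simeq A(s)(f(a),b),$$
*and under this identification:*

1. *the universal points are the invertible morphisms;*
2. *the identity points, and composition with $H(b,b')$, are those of $A(s)$;*
3. *composition $H(a_j',a_j)\to H_f(a_1,\dots,a_j',\dots,a_k;b)$ with a point $u$ is given by applying the functor $f(a_1,\dots,-,\dots,a_k)$ and postcomposing with $u$.*

Proof - We use two known results.

(i) The $T_X^+$-algebras in $\mathcal S$ are, naturally in $X$, the dendroidal Segal spaces with space of types $X$ [CH, §5.1]. By the completion theorem [CH] and the comparison of models [Ba, CHH], these are the $\infty$-operads with an essentially surjective map from $X$ to their types. Ordinary operads correspond to their nerves.

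(ii) Algebras in $\mathrm{Cat}_{(\infty,1)}$ of an $\infty$-operad are, compatibly with pullback, the cocartesian fibrations of $\infty$-operads over it, with maps preserving cocartesian operations. Operations act by cocartesian transport. Algebras in $\mathcal S$ correspond to left fibrations. See [Lu, §2.4.2] and [Heu].

First let $V=\mathcal S$. The map $P^+\to T_X^+$ is the left fibration classified by $P$. A map between left fibrations is a left fibration, so (ii) gives
$$\mathrm{Alg}_{P^+}(\mathcal S)\simeq\mathrm{Alg}_{T_X^+}(\mathcal S)_{/P},$$
naturally in $X$ and $P$. Take $P=O_X$, which maps fully faithfully to $O$. By (i), a triple $(O,X,H)$ is then the same as a map of $\infty$-operads $\pi:\mathcal Q\to O$, together with maps $X_s\to\mathcal Q_s$ to its fibers that are jointly essentially surjective onto $\mathcal Q$. The space $H_f(a;b)$ is the fiber of $\mathcal Q(a;b)$ over $f$.

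If $\pi$ is a cocartesian fibration and each $X_s\to\mathcal Q_s$ is essentially surjective, the cocartesian operations form a sufficient set. Conversely, suppose $H$ is representable. Every type of $\mathcal Q$ is equivalent to an element of $X$. Hence (1) says that tuples of universal points are cocartesian, and these supply all the required lifts. So $\pi$ is a cocartesian fibration. Any $y\in\mathcal Q_s$ receives an equivalence from some $a\in X$, lying over an invertible operation $g$ of $O$. This equivalence is cocartesian, so $y$ is equivalent in $\mathcal Q_s$ to the target of a universal point for $(g,a)$. Thus $X_s\to\mathcal Q_s$ is essentially surjective.

Now (ii) gives the equivalence for $\mathcal S$. The formula for $H$, and claims 1–3, express the unique factorization of an operation through a cocartesian one.

For general $V$, apply this equivalence to $V^{\rm op}$-diagrams in which $O$ and $X$ are constant. By Yoneda and Proposition 8, $H\mapsto\mathrm{Map}(-,H)$ identifies $\mathcal R(V)$ with the diagrams $v\mapsto H^v$ in $\mathcal R(\mathcal S)$ whose presheaves $v\mapsto H^v_f(a;b)$ lie in $V$. Indeed, a point of $H$ is universal exactly when its image in every $H^v$ is.

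On the other side, a diagram is an $O$-algebra $A$ in $\mathrm{Fun}(V^{\rm op},\mathrm{Cat}_{(\infty,1)})$, with maps $X_s\to A(s)^1$ that become essentially surjective in every $A(s)^v$. Each $f(a)$ is equivalent in $A(s)^1$ to an element of $X_s$. So the condition on presheaves says precisely that every $A(s)$ is as in Proposition 1. These diagrams form $\mathcal F(\mathrm{Cat}(V))$, and claims 1–3 carry over.

Finally, the equivalence of diagram categories commutes coherently with restriction along functors $\phi:V\to V'$. On both sides $\phi_*$ is characterized by $\mathrm{Map}(\phi_*Z,Z')\simeq\mathrm{Map}(Z,Z'\circ\phi)$. For $\mathcal F$ this follows from Proposition 1, and for $\mathcal R$ from Yoneda and Proposition 8. This proves naturality. ∎

We also write $\partial$ for the resulting functor $\mathcal F(\mathrm{Cat}(V))\to\mathcal A(V)$, which sends $(O,A,X)$ to the $(O_X)^+$-algebra $H$.

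## 3 $n$-Coherent Algebras

In Section 3.1 we recall the opetopic definitions. In Section 3.2 we match their recursion with Theorem 9.

### 3.1 Universal cells

An *$O$-opetopic set* $X$ consists of a set $X(0)$ over the types of $O$ and an $(O_{X(0)})^+$-opetopic set $X^-$. Iterating gives operads $O(m)$, an $O(m)$-opetopic set $X^{m-}$ for each $m$, and sets $X(m)=X^{m-}(0)$ of *$m$-cells*. The types of $O(m)$ are the *$m$-dimensional frames*. Cells in the same frame are *parallel*. A map of opetopic sets, over a morphism of operads, is a family of maps of cells compatible with frames.

A 1-cell in the frame $(f;a;b)$ has *infaces* $a_i$ and *outface* $b$. When $f$ is an identity we write it as $a\to b$. Omitting $b$ from the frame leaves a *niche*, and also omitting one $a_j$ leaves a *punctured niche*. The cell is an *occupant* of each. The $m$-dimensional versions of these notions are the 1-dimensional ones for $X^{(m-1)-}$.

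Given a cell $u$ with outface $b$, its *test niches* are the punctured niches, one dimension higher, for composing $u$ with an unspecified cell $b\to b'$. Here $b'$ is any cell parallel to $b$. Suppose also that $u$ occupies a punctured niche $p$, with $a_j$ filling the puncture. The *test niches of $(p,u)$* are the punctured niches for composing an unspecified cell $a_j'\to a_j$ with $u$, where $a_j'$ is any cell parallel to $a_j$. Each test niche comes in two versions, according to the order of its two infaces, and we include both.

**Definition 10.** Fix $n$. An $m$-cell, $m\ge1$, is *universal* if either $m>n$ and it is the only occupant of its niche, or $m\le n$ and its test niches are balanced. An $m$-dimensional punctured niche $p$ is *balanced* if either $m>n+2$ or:

- (B1) every cell in the frame prescribed for the outface of $p$ is the outface of a universal occupant of $p$; and
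- (B2) for every universal occupant $u$ of $p$, the test niches of $(p,u)$ are balanced.

The outface of a universal cell is a *composite* of its infaces. We call $X$ an *$n$-coherent $O$-algebra* if each niche has a universal occupant and every composite of universal cells is universal.

This is the definition of [BD, §4.1], except that the bound printed there is $m>n+1$. The bound $m>n+2$ makes factorizations of $n$-cells unique, and is the one implicit in Cheng's formulation [C2, §1.1].

**Example 11.** *The printed bound is too low.* Let $O$ be free on one nullary operation, and let $n=1$. Take one 0-cell, a nontrivial group $G$ of unary 1-cells, and one nullary 1-cell $u$, fixed by $G$. Fill all higher niches uniquely. With the printed bound, (B2) is automatic in dimension 2. Then $u$ is universal, since $G\to\{u\}$ is onto, and we obtain a 1-coherent algebra. According to [BD, §4.2] such algebras are representable functors, but the $G$-set $\{u\}$ is not representable.

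Let $\mathrm{Coh}_n$ be the category of pairs $(O,X)$ with $X$ an $n$-coherent $O$-algebra, and maps preserving universal cells. Its fiber over $O$ is $\mathrm{Coh}_n(O)$. Call a frame *globular* if it is 0-dimensional or has the form $(1_s;a;b)$ with $s$ globular.

**Definition 12.** A map $F:X\to Y$ in $\mathrm{Coh}_n(O)$ is an *equivalence* if the following holds for each globular frame $s$ of $X$ of dimension $m\le n$. If $m<n$, each cell $b$ in $F(s)$ admits a universal cell $F(a)\to b$ with $a$ in $s$. If $m=n$, then $F$ maps the cells in $s$ bijectively to those in $F(s)$.

For $O=I$ this is the recursive definition of [BD, §5], written out.

### 3.2 The comparison

Let $A$ be an $O$-algebra flagged by $X(0)$. A 1-dimensional punctured niche $p$ determines a map
$$A_p=f(a_1,\dots,-,\dots,a_k):A(s_j)\to A(s).$$

**Theorem 13.** *For each $n$ there is a functor $\mathrm{Coh}_n\to\mathcal F(\mathcal C_n)$, sending $X$ to an $O$-algebra $A=\Phi X$ flagged by $X(0)$, such that:*

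(a) *a 1-dimensional frame $(f;a;b)$ has a universal occupant if and only if $f(a)\simeq b$ in $A$;*

(b) *a 1-dimensional punctured niche $p$ is balanced if and only if $A_p$ is an equivalence.*

*For $n=0$, the functor $\Phi:\mathrm{Coh}_0\to\mathcal A(\mathrm{Set})$ is an equivalence. For $n\ge1$ there is a pullback square*
$$\begin{array}{ccc}
\mathrm{Coh}_n&\xrightarrow{\ X\mapsto X^-\ }&\mathrm{Coh}_{n-1}\\
\downarrow&&\downarrow{\scriptstyle\Phi}\\
\mathcal F(\mathcal C_n)&\xrightarrow{\quad\partial\quad}&\mathcal A(\mathcal C_{n-1}).
\end{array}$$

Proof - An opetopic set is 0-coherent exactly when every niche has a unique occupant. In dimension 1 this says that the 1-cells form the graphs of functions $f:\prod_iX(0)_{s_i}\to X(0)_s$. The existence of occupants in dimension 2 forces these functions to respect composition, identities and permutations. So $X(0)$ is an $O$-algebra. Inductively, each niche of dimension at least 2 then has just one possible outface, and the remaining condition is that each frame of such a dimension contain exactly one cell. Thus 0-coherent algebras and their maps are $O$-algebras and homomorphisms, and (a) holds.

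Condition (B1) says that $A_p$ is onto. A test niche of $(p,u)$ has dimension $2=n+2$, so it is balanced exactly when it satisfies (B1). That means that $A_p(a_j')=A_p(a_j)$ implies $a_j'=a_j$. This proves (b) for $n=0$.

Now let $n\ge1$. In dimensions at least 2, Definition 10 for $(X,n)$ is Definition 10 for $(X^-,n-1)$. So $X$ is $n$-coherent exactly when $X^-$ is $(n-1)$-coherent, each 1-dimensional niche has a universal occupant, and composites of universal 1-cells are universal.

Suppose $X^-$ is $(n-1)$-coherent and put $H=\Phi(X^-)$. This is an $(O_{X(0)})^+$-algebra in $\mathcal C_{n-1}$, and each of its points is represented by a 1-cell of $X$. Both test niches of a 1-cell $u$ at $b'$ determine the map $H(b,b')\to H_f(a;b')$ of composition with $u$. By (b) for $X^-$, the cell $u$ is therefore universal exactly when its point is. By (a) for $X^-$, the composites of a tree of 1-cells are exactly the cells representing its composite in $H$.

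By Proposition 8, it follows that $X$ is $n$-coherent exactly when $H$ is representable. Likewise, a map $F$ with $F^-$ in $\mathrm{Coh}_{n-1}$ preserves universal 1-cells exactly when $\Phi(F^-)$ preserves universal points. Hence
$$\mathrm{Coh}_n\simeq\mathcal R(\mathcal C_{n-1})\times_{\mathcal A(\mathcal C_{n-1})}\mathrm{Coh}_{n-1}.$$
Put $\Phi X=\partial^{-1}H$. Theorem 9 gives the pullback square, and its first claim gives (a).

By (a), condition (B1) says that $A_p$ is essentially surjective. Let $u$ be a universal occupant of $p$. By (b) for $X^-$ and claims 1 and 3 of Theorem 9, a test niche of $(p,u)$ at $a_j'$ is balanced exactly when $A_p$ is an equivalence on the hom object from $a_j'$ to $a_j$. Every $a_j$ occurs in some universal occupant, so (B2) says that $A_p$ is fully faithful. This proves (b). ∎

**Theorem 14.** *For every operad $O$ and every $n\ge0$, the functor $\Phi$ inverts exactly the equivalences, and induces an equivalence of $\infty$-categories*
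$$\mathrm{Coh}_n(O)[W^{-1}]\simeq\mathrm{Alg}_O(\mathcal C_n).$$

Proof - We show by induction that $\Phi:\mathrm{Coh}_n\to\mathcal A(\mathcal C_n)$ is a cover. For $n=0$ it is an equivalence. For $n\ge1$, Theorem 13 expresses it as a pullback of the previous cover followed by the cover of Proposition 6. Its fiber over $O$ is then a cover, hence a localization by Proposition 5.

Put $A_m=\Phi(X^{m-})$. By Theorem 9, $A_{m+1}(1_s;a;b)\simeq A_m(s)(a,b)$. So as $s$ runs over the globular $m$-dimensional frames, $A_m(s)$ runs over the $m$-fold iterated hom objects of $\Phi X$. By Theorem 13(a), Definition 12 says that $\Phi F$ is essentially surjective on these for $m<n$ and bijective for $m=n$. This is the condition for $\Phi F$ to be an equivalence. ∎

**Example 15.** *$n$-Categories.* Taking $O=I$, the homotopy category of $n$-categories defined in [BD, §5] is the homotopy category of $\mathcal C_n$.

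**Example 16.** *Monoidal and stable $n$-categories.* These are the $n$-coherent algebras of the associative operad $I^+$ and of the terminal untyped operad. The nerves of these operads are $E_1$ and $E_\infty$. So they model monoidal and symmetric monoidal $(n,n)$-categories.

**Example 17.** *The homotopy hypothesis.* Every $A_m(s)$, whether $s$ is globular or not, is an $m$-fold iterated hom object of $\Phi X$, by the formula in Theorem 9. Hence all cells of positive dimension in an $n$-category $X$ are universal exactly when all morphisms of $\Phi X$ are invertible. Such $(n,n)$-categories are the homotopy $n$-types. Pulling back our cover, we see that opetopic $n$-groupoids model homotopy $n$-types.

We also obtain the conjecture at the end of [BD, §4.2], which says that the two ways of composing with a cell are equivalences simultaneously.

**Proposition 18.** *Let $u$ be an $m$-cell of an $n$-coherent algebra, with $1\le m\le n$, and let $b'$ be parallel to its outface. If one of the two test niches of $u$ at $b'$ is balanced, so is the other.*

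Proof - They differ by a transposition of inputs, so they determine the same map in the algebra $\Phi(X^{m-})$. Apply Theorem 13(b). ∎

## 4 $\omega$-Coherent Algebras

In Section 4.1 we express an $(\infty,\infty)$-category as a tower of $(n,n)$-categories, and in Section 4.2 we give the opetopic definitions. Section 4.3 passes to the limit in Theorem 13. Section 4.4 constructs towers from opetopic sets, and Section 4.5 proves the comparisons.

### 4.1 $(\infty,\infty)$-Categories

Let $\mathcal C_\infty$ be the limit of the $\mathrm{Cat}_{(\infty,r)}$ along the functors that discard the noninvertible morphisms of top dimension. It contains $\mathrm{Cat}_{(\infty,r)}$ as the objects whose morphisms above dimension $r$ are invertible.

Following [ORW], the *coinductive isomorphisms* of $C\in\mathcal C_\infty$ form the largest class of morphisms, of all positive dimensions, such that each member $x:a\to b$ admits morphisms $y,z:b\to a$ and members $1\to y\circ x$ and $x\circ z\to1$. We call $C$ *coinductively complete* if they are all invertible. Equivalently, in $C$ and in each of its iterated hom objects, objects joined by a coinductive isomorphism are equivalent. These $C$ form a proper full subcategory $\mathcal C_\omega\subset\mathcal C_\infty$, closed under products [ORW]. By downward induction on dimension, it contains every $\mathrm{Cat}_{(\infty,r)}$.

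Let $h:\mathcal C_1\to\mathcal C_0$ take isomorphism classes of objects. Applying $\mathrm{Cat}$ repeatedly gives functors $h:\mathcal C_{n+1}\to\mathcal C_n$. The next statement is a form of the convergence of Postnikov towers; compare [HNP].

**Proposition 19.** *We have $\mathcal C_\infty\simeq\lim_n\mathcal C_n$ and $\mathcal C_\infty\simeq\mathrm{Cat}(\mathcal C_\infty)$. The projections $h_n:\mathcal C_\infty\to\mathcal C_n$ satisfy $h_0C=\pi_0C^\simeq$ and $h_{n+1}=(h_n)_*$.*

Proof - Call a tower $\cdots\to V_1\to V_0$ of functors preserving finite products *good* if $V_{n+1}\to V_n$ acts on spaces of points by $n$-truncation. Its *successor* is the tower
$$\cdots\to\mathrm{Cat}(V_1)\to\mathrm{Cat}(V_0)\to\mathrm{Set},$$
whose last functor is $C\mapsto\pi_0C^\simeq$. Taking the $n$-truncations of the mapping spaces of an $\infty$-category takes the $(n+1)$-truncation of its space of objects. So the successor of a good tower is good.

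For a good tower, $\mathrm{Cat}(\lim V_n)\simeq\lim\mathrm{Cat}(V_n)$. To see this, take a compatible family $(C_n)$ and pull each $C_n$ back to the space of objects $Y=\lim C_n^\simeq$. The results form a categorical algebra in $\lim V_n$. Its spaces of equivalences are the limits of those of the $C_n$, which are the path spaces of $Y$, so it is complete. This construction is inverse to the evident functor: the comparison maps are fully faithful by construction, and essentially surjective because Postnikov towers of spaces converge.

The tower $(\mathcal C_n)$ is its own successor, and is good by induction on $n$. Hence $\mathrm{Cat}(\lim\mathcal C_n)\simeq\lim\mathcal C_n$. The tower $(\mathcal S_{\le n})$ of $n$-types is also good, and its successor maps to it by $C\mapsto C^\simeq$. Taking successors of this map repeatedly gives a double tower. Its $(n,r)$ entry is $\mathrm{Cat}^r(\mathcal S_{\le n-r})$ for $r\le n$, and $\mathcal C_n$ for $r\ge n$. The limit over $n$ is $\mathrm{Cat}_{(\infty,r)}$, and the limit over $r$ is $\mathcal C_n$. Interchanging limits completes the proof. ∎

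### 4.2 Systems

We now delete the dimension bounds from Definition 10.

**Definition 20.** A *system* on an $O$-opetopic set is a set $U$ of cells of positive dimension and a set $B$ of punctured niches, such that:

- (S1) every niche has an occupant in $U$;
- (S2) if a cell in $U$ of dimension at least 2 has all its infaces in $U$, its outface is in $U$;
- (S3) the test niches of each $u\in U$ lie in $B$;
- (S4) each $p\in B$ satisfies (B1) and (B2), reading 'in $U$' for 'universal' and 'in $B$' for 'balanced'.

A *composite* now means the outface of a cell in $U$. The system is *saturated* if also:

- (S5) whenever a cell in $U$ occupies a test niche arising in (S3) or (S4) and has its outface in $U$, the inface filling the puncture is in $U$;
- (S6) if $x:a\to b$ and $y:b\to a$ have composites in both orders that lie in $U$, then $x\in U$.

**Definition 21.** An *$\omega$-coherent $O$-algebra* is an $O$-opetopic set that admits a system. A *stratified $O$-algebra* is an $O$-opetopic set equipped with a set $U$ that belongs to some saturated system.

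Stratified algebras and maps preserving $U$ form a category $\mathrm{Str}$, with fibers $\mathrm{Str}(O)$. In a stratified algebra write $a\sim b$ if there is a cell $a\to b$ in $U$. We shall see that this is an equivalence relation. A map in $\mathrm{Str}(O)$ is an *equivalence* if it is bijective on $\sim$-classes in each globular frame.

### 4.3 Towers

Let $\mathcal P$ be the limit of the infinite zigzag
$$\mathcal F(\mathcal C_\infty)\xrightarrow{\partial}\mathcal A(\mathcal C_\infty)\leftarrow\mathcal F(\mathcal C_\infty)\xrightarrow{\partial}\mathcal A(\mathcal C_\infty)\leftarrow\cdots.$$
An object $\xi$ consists of an opetopic set $X$ and $O(m)$-algebras $A_m$ in $\mathcal C_\infty$, flagged by $X(m)$, with $A_{m+1}\simeq\partial A_m$. As before, the $A_m(s)$ are, up to equivalence, the $m$-fold iterated hom objects of $A_0$, and all of these occur for globular $s$. The functor
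$$\Phi:\mathcal P\to\mathcal A(\mathcal C_\infty),\qquad\xi\mapsto A_0,$$
is a cover, since it is the limit of a tower of pullbacks of the cover in Proposition 6.

An $(m+1)$-cell of $X$ represents a morphism $f(a)\to b$ in some $A_m(s)$. Let $U_\xi$ consist of the cells representing invertible morphisms. Let $B_\xi$ consist of the punctured niches $p$ for which $(A_m)_p$ is an equivalence.

**Proposition 22.** *We have $\mathcal P\simeq\lim_n\mathrm{Coh}_n$. The $n$th component $\xi_n$ of $\xi$ has the cells of $X$ below dimension $n$, and continues with the 0-coherent algebra $h_0A_n$. The pair $(U_\xi,B_\xi)$ is a saturated system, and $\xi\mapsto(X,U_\xi)$ is a fully faithful functor $\mathcal P\to\mathrm{Str}$.*

Proof - Both $\mathcal A$ and $\mathcal F$ preserve the limit in Proposition 19. For $\mathcal F$ we use that $h_n$ does not change the set of equivalence classes of objects. Since $\partial$ is natural, our zigzag is the limit over $n\ge1$ of the zigzags
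$$\mathcal F(\mathcal C_n)\to\mathcal A(\mathcal C_{n-1})\leftarrow\mathcal F(\mathcal C_{n-1})\to\cdots\leftarrow\mathcal F(\mathcal C_1)\to *\leftarrow *\to\cdots.$$
By Theorem 13, the $n$th of these has limit $\mathrm{Coh}_n$. This proves the first two claims. The transition functor $\mathrm{Coh}_{n+1}\to\mathrm{Coh}_n$ replaces the 1-coherent algebra $Y^{n-}$ by its algebra of isomorphism classes.

A frame $(f;a;b)$ has an occupant in $U_\xi$ exactly when $f(a)\simeq b$. This gives (S1), and shows that composites of cells represent composites of points. Then (S2) follows from Proposition 8, and (S3) and (S4) from Theorem 9. Condition (S5) holds because invertible morphisms satisfy two-out-of-three and are reflected by equivalences. Condition (S6) holds because a morphism with a left and a right inverse is invertible.

Invertibility of a 1-morphism is detected by $h_1$. So for $1\le m\le n$, an $m$-cell lies in $U_\xi$ exactly when its image in $\xi_n$ is universal. A map of towers therefore gives a map in $\mathrm{Str}$. It is determined by that map, since the $n$-cells of $\xi_n$ are classes of cells of $X$ and its higher cells are determined by their frames. Conversely, a map in $\mathrm{Str}$ preserves the relations $f(a)\simeq b$, so it induces homomorphisms of the algebras $h_0A_n$. It thus induces compatible maps of the $\xi_n$, and these preserve universal cells. ∎

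### 4.4 Quotients

Fix a system $(U,B)$ on $X$. It restricts to a system on each $X^{m-}$.

**Definition 23.** An $O(m)$-algebra $A$ in $\mathcal C_k$, flagged by $X(m)$, is *adapted* if:

- (A1) $f(a)\simeq b$ whenever the $(m+1)$-dimensional frame $(f;a;b)$ has an occupant in $U$;
- (A2) $A_p$ is an equivalence for each $(m+1)$-dimensional $p\in B$.

A *quotient* $q$ of $X$ is a sequence of adapted algebras $Q_m$ in sets, with flags $q:X(m)\to Q_m$.

By (A1) and (S1), a quotient is determined by the equivalence relations it induces on cells. For the same reason, if $q$ refines $q'$ then the maps $Q_m\to Q'_m$ are homomorphisms. When checking (A2) for sets only injectivity is needed, since surjectivity follows from (A1) and (B1).

**Proposition 24.** *Let $H$ be an adapted $O(m+1)$-algebra in $\mathcal C_k$. Then $H$ is representable, the $(m+1)$-cells in $U$ give universal points, and $A=\partial^{-1}H$ is adapted.*

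Proof - The cells in $U$ give universal points by (S3) and (A2). These form a sufficient set by (S1), (S2) and (A1). Claim 1 of Theorem 9 then gives (A1) for $A$.

Let $p\in B$ have dimension $m+1$. By (B1), $A_p$ is essentially surjective. For each $a_j$ choose an occupant $u\in U$ with $a_j$ in the puncture. The test niches of $(p,u)$ lie in $B$, so they determine equivalences in $H$. By claim 3 of Theorem 9, $A_p$ is fully faithful. ∎

Given a quotient $q$, we may therefore define a quotient $\Gamma q$, whose $m$th algebra is $h\,\partial^{-1}Q_{m+1}$. It identifies $a$ with $b$ when some cell $a\to b$ becomes invertible in $Q_{m+1}$. The operation $\Gamma$ preserves refinement, and its definition does not involve the system.

**Proposition 25.** *If $\Gamma q=q$, there is an object $\xi\in\mathcal P$, depending only on $X$ and $q$, with underlying opetopic set $X$ and $h_0A_m=Q_m$. Moreover $U\subseteq U_\xi$ and $B\subseteq B_\xi$.*

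Proof - Let $\xi_n$ have the cells of $X$ below dimension $n$ and continue with the 0-coherent algebra $Q_n$. Apply Proposition 24 and Theorem 13 successively, starting at $Q_n$. We find that $\xi_n$ is $n$-coherent, that the cells of $U$ of dimension at most $n$ are universal in it, and that $\Phi(\xi_n^{m-})$ is adapted for $m\le n$.

The equation $\Gamma q=q$ says that the $\xi_n$ form a tower. This defines $\xi$, with $U\subseteq U_\xi$. Each $h_kA_m$ is adapted and the $h_k$ jointly detect equivalences, so $B\subseteq B_\xi$. ∎

### 4.5 The comparison

**Theorem 26.** *The functor $\mathcal P\to\mathrm{Str}$ is an equivalence. For every operad $O$,*
$$\mathrm{Str}(O)[W^{-1}]\simeq\mathrm{Alg}_O(\mathcal C_\infty).$$

Proof - Let $(U,B)$ be a saturated system on $X$. By (S1) and (S2), applied to nullary and binary composites, $\sim$ is reflexive and transitive. Suppose $u,u'\in U$ occupy the same niche, with outfaces $b,b'$. By (S3) and (B1), $u'$ is a composite of $u$ with a cell $b\to b'$. That cell lies in $U$ by (S5), so $b\sim b'$. Taking $u:a\to b$ and $u':a\to a$ shows that $\sim$ is symmetric.

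Put $Q_m=X(m)/{\sim}$, and define $f(qa)=qb$ when $(f;a;b)$ has an occupant in $U$. By (S1) and (S2), this condition depends only on the classes of the $a_i$ and of $b$. By the previous paragraph it determines $qb$. Applying (S1) and (S2) to arbitrary trees gives the algebra laws, and (A1) is clear.

For (A2), suppose that $p\in B$ sends both $qa_j$ and $qa_j'$ to $qb$. Choose corresponding occupants $u,u'\in U$ with outface $b$. By (S4), $u'$ is a composite of a cell $a_j'\to a_j$ with $u$, and that cell lies in $U$ by (S5). So $q$ is a quotient.

A cell $x:a\to b$ in $U$ is invertible in $Q_{m+1}$, by Proposition 24. Conversely, suppose that $x$ has an inverse there, represented by $y$. Their composites are related by $\sim$ to nullary composites, so they lie in $U$ by (S2). Then $x\in U$ by (S6). Hence $\Gamma q=q$, and Proposition 25 gives $\xi$ with $U\subseteq U_\xi$.

Any $u'\in U_\xi$ is a composite of some $u\in U$ in its niche with a cell $x$, by (S1), (S3) and (B1). Both $u$ and $u'$ give universal points of the quotient, so $x$ is invertible there. Thus $x\in U$, and $u'\in U$ by (S2). So $U=U_\xi$, and Proposition 22 gives $\mathcal P\simeq\mathrm{Str}$.

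The fiber of $\Phi$ over $O$ is a cover, hence a localization. A map $\Phi F$ is invertible exactly when every $h_n\Phi F$ is. This holds exactly when it is bijective on equivalence classes of objects in every iterated hom object, that is, when $F$ is an equivalence. ∎

**Theorem 27.** *Every $\omega$-coherent $O$-algebra has a largest system, and this system is saturated. Call its cells universal, and let $\mathrm{Coh}_\omega(O)$ be the resulting full subcategory of $\mathrm{Str}(O)$. Then*
$$\mathrm{Coh}_\omega(O)[W^{-1}]\simeq\mathrm{Alg}_O(\mathcal C_\omega).$$
*For each $r\ge0$, the $\omega$-coherent $O$-algebras whose cells above dimension $r$ are all universal localize to $\mathrm{Alg}_O(\mathrm{Cat}_{(\infty,r)})$.*

Proof - Let $(U,B)$ be a system on $X$. We first construct a quotient $q^0$. By (S1), the occupied frames are closed under composition, identities and permutations. So we obtain a preorder by writing $a\le b$ when there is a cell $a\to b$. Let $q^0$ identify $a$ and $b$ when $a\le b\le a$.

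Suppose $u\in U$ lies in the frame $(f;a;b)$. By (S3) and (B1), the frame $(f;a;b')$ is occupied exactly when $b\le b'$. We may thus define $f(q^0a)$ to be the class of a least $b$ for which $(f;a;b)$ is occupied. This depends only on $q^0a$, and not on the system. It satisfies (A1), and the algebra laws follow from (S1) and (S2).

For (A2), suppose that $p\in B$ sends the classes of $a_j$ and $a_j'$ to the same class. Choose an occupant $u\in U$ with $a_j$ in the puncture and outface $b$. Some occupant has $a_j'$ in the puncture and outface $b$. By (S4) it factors through $u$, giving $a_j'\le a_j$. By symmetry the two classes agree. So $q^0$ is a quotient.

Put $q^{\alpha+1}=\Gamma q^\alpha$. At a limit ordinal $\lambda$, let $Q_m^\lambda$ be the image of $X(m)$ in the product algebra $\prod_{\alpha<\lambda}Q_m^\alpha$. It is a subalgebra by (S1) and (A1). It inherits (A1) and the injectivity in (A2), so $q^\lambda$ is a quotient.

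Since $q^1$ refines $q^0$ and $\Gamma$ preserves refinement, these equivalence relations decrease. They therefore stabilize at a quotient $q^*$ with $\Gamma q^*=q^*$. The sequence is the same for every system on $X$. By Proposition 25, the saturated system determined by $q^*$ contains every system, which proves the first claim.

Now take any $\xi\in\mathcal P$, with underlying opetopic set $X$, and construct the $q^\alpha$ using $(U_\xi,B_\xi)$. For $m$-cells $a,b$ in a frame $s$, we claim that
$$q^*a=q^*b\iff\text{there is a coinductive isomorphism }a\to b\text{ in }A_m(s).\tag{2}$$

Suppose $x$ represents a coinductive isomorphism $a\to b$. We prove $q^\alpha a=q^\alpha b$ by induction on $\alpha$, for all dimensions at once. For $\alpha=0$ there are cells in both directions, and limit ordinals are immediate. The statement for $\alpha$, one dimension up, shows that $x$ has a left and a right inverse in $Q^\alpha_{m+1}$. This gives the statement for $\alpha+1$.

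Conversely, consider the morphisms represented by cells that become invertible in $q^*$. If $x$ is such a cell and $y$ represents its inverse, then $q^*$ identifies their composites with identities. As $q^*=\Gamma q^*$, these identifications are witnessed, in either direction, by cells of the same kind one dimension up. So all these morphisms are coinductive isomorphisms. When $q^*a=q^*b$, one of them joins $a$ to $b$. This proves (2).

The set $U_\xi$ and the quotient $(h_0A_m)$ determine each other. So $U_\xi$ is the set of universal cells exactly when this quotient is $q^*$. By (2), that happens exactly when coinductively isomorphic objects of every $A_m(s)$ are equivalent, that is, when $A_0$ takes values in $\mathcal C_\omega$. Thus $\mathrm{Coh}_\omega(O)$ is the inverse image of $\mathrm{Alg}_O(\mathcal C_\omega)$ under the cover $\Phi$, and Proposition 5 applies.

Finally, $U_\xi$ contains all cells above dimension $r$ exactly when all morphisms of $A_0$ above dimension $r$ are invertible. Since $\mathrm{Cat}_{(\infty,r)}\subseteq\mathcal C_\omega$, one more pullback proves the last claim. ∎

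With $r=0$ and $O=I$, this is the homotopy hypothesis for opetopic $\omega$-groupoids.

## 5 Unordered Infaces

Most later authors do not distinguish opetopes that differ only in the order of their infaces [HMP, Le, KJBM]; see [C1] for the relation to [BD]. Call an operad *$\Sigma$-free* if, for each $k$, the symmetric group acts freely on the set of all its $k$-ary operations. For such an operad $P$ there is a reduced slice $P^\oplus$, the slice construction for polynomial monads [KJBM]. Its types are the orbits of operations of $P$, and its operations are trees of orbits with their nodes ordered.

Using $\oplus$ in place of $+$ defines *reduced* $O$-opetopic sets, whose frames and niches are taken up to reordering of infaces. For $O=I$ these are the multitopic sets.

**Theorem 28.** *For $\Sigma$-free $O$, Theorems 14, 26 and 27 also hold for reduced $O$-opetopic sets.*

Proof - The operad $O_X$ is $\Sigma$-free because it maps to $O$. The operad $P^\oplus$ is $\Sigma$-free because trees of orbits have no nontrivial automorphisms. So we may replace $\mathrm{Op}$ by its full subcategory of $\Sigma$-free operads throughout.

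There is a natural map $P^+\to P^\oplus$, surjective on types. Given a tree of orbits, representatives for its nodes determine a unique planar structure. A representative for its composite then determines a unique permutation of the leaves. So the map is bijective on operations of each profile, and is an equivalence of $\infty$-operads. Hence Theorem 9 holds with $\oplus$ in place of $+$. The later proofs use the slice construction only through that theorem and the composition of frames along trees, so they apply unchanged. ∎

## 6 Conclusions

By the test proposed in [BD], the opetopic definition, with the bound corrected as in Definition 10, agrees with the standard models in every finite dimension. The same holds for algebras of any operad. In infinite dimensions, Theorem 26 is the opetopic counterpart of the theorem that saturated complicial sets model $\mathcal C_\infty$ [ORW2]. Theorem 27 says what is lost when the markings are dropped: exactly the distinction between equivalences and coinductive isomorphisms.

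Some questions remain. Our maps preserve universal cells, whereas Cheng's theorem for $n=2$ also identifies arbitrary opetopic maps with lax functors. Such maps enter the microcosm principle of [BD, §4.3], and we have not compared them for $n>2$. We have also not compared Definition 21 with Makkai's definition [M], or constructed a model structure presenting our localizations.
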